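# Modular duality for $q$-difference equations, the unit circle, and confluence

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every linear $q$-difference system with rational coefficients, $q=e^{2\pi i\tau}$, we attach a dual system for $\tilde q=e^{2\pi i/\tau}$. We prove that this is an equivalence of tensor categories for every $\tau\in\mathbb C\setminus(-\infty,0]$, with no hypothesis on the singularities and no Diophantine condition. This extends Birkhoff's Riemann–Hilbert correspondence to $|q|=1$. We deduce a duality for holonomic modules over the quantum torus which commutes with the Fourier transform. Finally we let $q$ tend to $1$, in particular along the unit circle. The dual system then degenerates into the monodromy of a differential system, or into the connection matrix of a difference system.

## 1 Introduction

### 1.1 The problem

Three kinds of Fuchsian systems with rational coefficients have a classical transcendental invariant.

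1. A differential system has its monodromy representation.
2. A difference system $Y(x+h)=A(x)Y(x)$ has canonical solutions on the right and on the left. Their quotient is a periodic matrix.
3. A $q$-difference system $Y(qx)=A(x)Y(x)$ with $|q|\ne1$ has local solutions at $0$ and $\infty$. Their quotient is essentially an elliptic matrix.

The last two invariants are due to Birkhoff [Bi]. The third has been extended to irregular systems and to Galois theory [vPS, RSZ, RS], and Kontsevich and Soibelman have announced a version for holonomic modules. The three theories are linked by confluence [Sa, Ro, Du]. Duval and Roques [DR] place these limits in a single family $x\mapsto qx+h$, with $q\ge1$ real.

These constructions fail for $|q|=1$, $q\neq 1$. Small divisors can make the local solutions diverge. Even convergent ones need not have a common domain. Di Vizio [DV] gave a local classification under Diophantine conditions; see also [SV]. The global question is what replaces Birkhoff's correspondence on the unit circle.

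The closest earlier work is the monodromization method of Buslaev and Fedotov [BF]. For a class of $SL_2$-valued trigonometric polynomials and a real step, they construct minimal entire solutions whose monodromy is again a trigonometric polynomial. In rank one such solutions are built from Faddeev's quantum dilogarithm [Fa]; see also [Ru]. Krichever [Kr] solves rational and elliptic difference systems by a Riemann–Hilbert problem on a strip. For certain hypergeometric modules, Garoufalidis and Wheeler [GW] continue products of $q$-series and $\tilde q$-series to the cut $\tau$-plane. The use of a strip, of minimal growth and of the pair $(q,\tilde q)$ comes from these works.

Here we treat every rational system, of any rank, for every $q\in\mathbb C^*$. Its invariant is a rational $\tilde q$-difference system, and this invariant is complete (Theorem 1). Theorem 2 is the corresponding statement for holonomic modules. It is modelled on Kashiwara's duality between $\mathcal D$-modules on a complex manifold and on its conjugate [Ka], whose irregular case is due to Sabbah and Mochizuki (see [Sab]). Theorem 3 treats confluence.

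After fixing notation we state the three theorems. Section 2 studies the function spaces, and each of the remaining sections proves one theorem.

### 1.2 Notation

Fix $b\in\mathbb C$ with $\beta=\operatorname{Re}b>0$. Let $u$ be a complex variable, and put
$$\tau=b^2,\quad q=e^{2\pi i\tau},\quad \tilde q=e^{2\pi i/\tau},\quad x=e^{2\pi ibu},\quad \tilde x=e^{2\pi iu/b},$$
$$\sigma f(u)=f(u+b),\qquad \tilde\sigma f(u)=f(u+1/b).$$
Then $\sigma x=qx$, $\sigma\tilde x=\tilde x$, $\tilde\sigma\tilde x=\tilde q\tilde x$ and $\tilde\sigma x=x$. Every $q\in\mathbb C^*$ arises in this way, and $|q|=1$ exactly when $b$ is real. Replacing $b$ by $1/b$ exchanges the objects with and without a tilde.

Write $K=\mathbb C(x)$ and $\tilde K=\mathbb C(\tilde x)$. For $q\ne1$ and $h\neq0$, the variable $\xi=h(x-1)/(q-1)$ satisfies $\sigma\xi=q\xi+h$, which gives the operators of [DR]. The *ends* of a vertical strip are its parts where $\pm\operatorname{Im}u$ is large.

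**Definition 1.** A meromorphic function $f$ on $\mathbb C$ is *moderate* if for every $R$ there is $C$ such that $f$ is holomorphic and $|f(u)|\le e^{C|\operatorname{Im}u|}$ for $|\operatorname{Re}u|\le R$, $|\operatorname{Im}u|\ge C$. These functions form a ring $\mathcal M$, stable under all translations.

For $A\in GL_n(K)$, a *moderate fundamental matrix* of
$$\sigma Y=AY\tag{1}$$
is a solution $Y\in GL_n(\mathcal M)$. Its *dual matrix* is $\tilde A=(\tilde\sigma Y)^{-1}Y$, so that $\tilde\sigma(Y^{-1})=\tilde AY^{-1}$.

A *$q$-difference module* is a finite-dimensional $K$-vector space $V$ with a $\sigma$-semilinear bijection $\Phi$. We put
$$V^\sharp=(\mathcal M\otimes_KV)^{\sigma\otimes\Phi},$$
equipped with the operator $\tilde\sigma\otimes1$.

**Definition 2.** A *Fuchsian family* consists of $b(\lambda)$ and $A_\lambda\in GL_n(K)$, with $\lambda$ in a complex manifold, subject to the following conditions. Both $A_\lambda$ and $A_\lambda^{-1}$ have the form $P_\lambda(x)/p_\lambda(x)$, with $p_\lambda$ monic of constant degree, $p_\lambda(0)\ne0$ and $\deg P_\lambda\le\deg p_\lambda$. The number $b(\lambda)$ and all the coefficients are holomorphic in $\lambda$.

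Let $\mathcal D=\mathbb C\langle x^{\pm1},\sigma^{\pm1}\rangle$ be the quantum torus, with $\sigma x=qx\sigma$ as operators. Define $\tilde{\mathcal D}$ in the same way. A left $\mathcal D$-module $M$ is *holonomic* if it is finitely generated and each element is killed by a nonzero operator. Let $r(M)$ and $r'(M)$ be its ranks over $\mathbb C[x^{\pm1}]$ and $\mathbb C[\sigma^{\pm1}]$.

**Definition 3.** Let $\mathcal S$ be the Fréchet space of entire functions for which all the norms
$$\|\varphi\|_{R,N}=\sup_{|\operatorname{Re}u|<R}e^{N|\operatorname{Im}u|}|\varphi(u)|$$
are finite, and let $\mathcal S'$ be its continuous dual.

These spaces appear in [Ha], and spaces of this kind are used for the modular double in [FG]. They do not depend on $b$. The algebras $\mathcal D$ and $\tilde{\mathcal D}$ act on $\mathcal S'$ by $\langle xf,\varphi\rangle=\langle f,x\varphi\rangle$ and $\langle\sigma f,\varphi\rangle=\langle f,\sigma^{-1}\varphi\rangle$, and likewise with tildes. The two actions commute. We put
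$$\operatorname{Sol}(M)=\operatorname{Hom}_{\mathcal D}(M,\mathcal S'),$$
which is a $\tilde{\mathcal D}$-module.

The operators
$$\mathcal F\varphi(u)=\frac1i\int_{i\mathbb R}e^{-2\pi iuv}\varphi(v)\,dv,\qquad \mathcal G\varphi=e^{\pi iu^2}\varphi$$
are automorphisms of $\mathcal S$ (for $\mathcal F$, shift the contour and use Fourier inversion). They extend to $\mathcal S'$ by transposition and satisfy
$$\mathcal F\sigma=x\mathcal F,\qquad \mathcal Fx=\sigma^{-1}\mathcal F,\qquad \mathcal Gx=x\mathcal G,\qquad \mathcal G^{-1}\sigma\mathcal G=e^{\pi ib^2}x\sigma,\tag{2}$$
together with the same relations for $1/b$. They therefore induce automorphisms of $\mathcal D$ and of $\tilde{\mathcal D}$, which lift generators of $SL_2(\mathbb Z)$.

### 1.3 The three theorems

**Theorem 1.** *Let $\operatorname{Re}b>0$.*

1. *Every system (1) has a moderate fundamental matrix $Y$, unique up to a right factor in $GL_n(\tilde K)$. Its dual matrix lies in $GL_n(\tilde K)$. One can choose $Y^{\pm1}$ holomorphic outside $S+b\mathbb Z$, where $S$ is the set of poles of $A^{\pm1}$ in the $u$-plane.*
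2. *The functor $V\mapsto V^\sharp$ is an equivalence of tensor categories from $q$-difference modules over $K$ to $\tilde q$-difference modules over $\tilde K$. The same construction for $1/b$ is a quasi-inverse.*
3. *In a Fuchsian family, locally in $\lambda$, one can choose moderate fundamental matrices $Y_\lambda$ which are meromorphic in $(u,\lambda)$.*

Thus $A\mapsto\tilde A$ is a bijection between classes of systems modulo rational gauge transformations. If $A\in GL_n(\mathbb C[x^{\pm1}])$, one can take $\tilde A\in GL_n(\mathbb C[\tilde x^{\pm1}])$, which gives monodromization in every rank.

For $\tau\notin\mathbb Q$, the two systems have isomorphic Galois groups, since these are Tannakian groups [vPS, §1.4]. Moreover the category then depends only on the orbit of $\tau$ under $GL_2(\mathbb Z)$. Indeed $\tau\mapsto\tau+1$ does not change $q$, and $\tau\mapsto-\tau$ corresponds to $\Phi\mapsto\Phi^{-1}$.

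To compare with Birkhoff's theory, suppose that $|q|\ne1$ and $A(0)=A(\infty)=I$. Let $Y_0(x)$ and $Y_\infty(x)$ be the local solutions tangent to $I$. The matrices $\tilde Y_0=Y^{-1}Y_0$ and $\tilde Y_\infty=Y^{-1}Y_\infty$ are $\sigma$-invariant and solve the dual system. By their growth they are meromorphic at $\tilde x=0$ and $\tilde x=\infty$ respectively. Finally
$$\tilde Y_\infty^{-1}\tilde Y_0=Y_\infty^{-1}Y_0 .$$
So the two systems have the same connection matrix. Off the unit circle a duality is thus implicit in the known classifications. Part 3 continues it analytically to real $\tau$, where there is no connection matrix.

**Theorem 2.** *Let $\operatorname{Re}b>0$ and $\tau\notin\mathbb Q$.*

1. *The $\mathcal D$-module $\mathcal S'$ is injective. In particular every nonzero $P\in\mathcal D$ maps $\mathcal S'$ onto itself.*
2. *The functor $\operatorname{Sol}$ is an anti-equivalence from holonomic $\mathcal D$-modules to holonomic $\tilde{\mathcal D}$-modules. It preserves $r$ and $r'$, and the evaluation map*
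$$M\longrightarrow\operatorname{Hom}_{\tilde{\mathcal D}}(\operatorname{Sol}(M),\mathcal S')$$
*is an isomorphism.*
3. *$\operatorname{Sol}$ commutes with twisting by the automorphisms induced by $\mathcal F$ and $\mathcal G$.*

For confluence, fix $\theta\in(-\pi/2,\pi/2)$ and let $b=\varepsilon e^{i\theta}$ with $\varepsilon\to0^+$. The value $\theta=-\pi/4$ gives real $q>1$, and $\theta=0$ gives $|q|=1$. We use the variables $z=bu$ and $w=u/b$. Thus $x=e^{2\pi iz}$, $\tilde x=e^{2\pi iw}$, and $\xi\to hw$.

**Theorem 3.**

1. *Let $B(x)$ be a rational matrix, finite at $0$ and $\infty$. Let $\Gamma=z_0+ie^{i\theta}\mathbb R$ be a line avoiding the poles of $B(e^{2\pi iz})$. Let $U$ be the set of points whose segment to $\Gamma$ in the direction $\pm e^{2i\theta}$ contains no pole. Let $X$ be the solution of $x\,dX/dx=BX$ on $U$ with $X(z_0)=I$. For small $\varepsilon$, the system*
$$\sigma Y=(I+(q-1)B)Y$$
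*has a moderate fundamental matrix $Y_b=X+O(\tau)$, locally uniformly on $U$. On $U\cap(U-1)$ its dual matrix tends to the locally constant monodromy matrix $X(z+1)^{-1}X(z)$.*
2. *Let $h\ne0$ and $A\in GL_n(\mathbb C(\xi))$ with $A(\infty)=I$. For small $\varepsilon$, the system $Y(q\xi+h)=A(\xi)Y(\xi)$ has moderate fundamental matrices $Y_b^\pm$ which tend to the right and left solutions $Y^\pm$ of $Y(w+1)=A(hw)Y(w)$. The convergence is locally uniform outside the integer translates of the poles of $A(hw)^{\pm1}$. Up to a constant left factor, the dual matrix of $Y_b^+$ is $(Y_b^-)^{-1}Y_b^+$, which tends to the periodic connection matrix $(Y^-)^{-1}Y^+$.*

For $\theta=0$, the components of $U\cap(U-1)$ correspond to the annuli between the circles $|x|=|a|$, where $a$ runs over the poles of $B$. The limits in part 1 are the inverses of the monodromies around these annuli. They generate the monodromy group when the poles have distinct moduli. No non-resonance or Jordan form hypothesis is needed.

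Theorem 1(1–2) and Theorem 2 allow irregular singularities. Dependence on parameters and confluence are proved only for Fuchsian systems.

## 2 Some properties of moderate functions

### 2.1 Periodic functions

**Lemma 1.**

(i) *The fields $K$ and $\tilde K$ lie in $\mathcal M$. Moreover $\mathcal M^\sigma=\tilde K$ and $\mathcal M^{\tilde\sigma}=K$.*

(ii) *Let $Y$ be holomorphic on a vertical strip of width greater than $\beta$, and $O(e^{C|\operatorname{Im}u|})$ at both ends. Suppose that (1) holds whenever $u$ and $u+b$ lie in the strip. Then $Y$ extends to a solution with entries in $\mathcal M$.*

*Proof.* On a vertical strip,
$$\log|x|=-2\pi\beta\operatorname{Im}u+O(1),\qquad \log|\tilde x|=-2\pi\operatorname{Re}(1/b)\operatorname{Im}u+O(1).$$
This gives the inclusions. A $\sigma$-invariant element of $\mathcal M$ is a meromorphic function of $\tilde x\in\mathbb C^*$. The strip $0\le\operatorname{Re}u\le\beta$ maps onto $\mathbb C^*$, so this function has polynomial growth at $0$ and $\infty$, and it is rational. The statement for $\tilde\sigma$ is symmetric.

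For (ii), extend $Y$ by the equation. Any vertical strip is covered by finitely many translates of the given one under $b\mathbb Z$, and $A^{\pm1}$ are moderate. ∎

### 2.2 A Cauchy kernel

**Lemma 2.** *Let $L$ be an automorphism of a finite-dimensional space, and let $\delta>0$. There exist $\delta'\in(0,\delta)$ and a meromorphic operator-valued function $k$ with the following properties. It satisfies $k(u+b)=Lk(u)$. Its poles are simple and lie in $b\mathbb Z$, with residue $I$ at $0$. The function $e^{\delta'\operatorname{Im}u}\|k(u)\|$ is integrable for area measure on every vertical strip.*

*Proof.* Take
$$k(u)=\frac{2\pi i}{b}\,\frac{e^{u\Lambda}}{\tilde x-1},\qquad e^{b\Lambda}=L.$$
Each eigenvalue $\nu$ of $\Lambda$ may be changed by a multiple of $2\pi i/b$. For $\delta'$ outside a discrete set we can therefore arrange that
$$\delta'<\operatorname{Im}\nu<\delta'+2\pi\operatorname{Re}(1/b)$$
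for all $\nu$. The first inequality gives exponential decay of the weighted kernel at the upper end, and the second gives it at the lower end. Simple poles are locally integrable. ∎

### 2.3 Multiplication of generalized functions

Let $\Delta\subset\mathcal S'$ be the span of the Dirac masses $\delta_a$, $a\in\mathbb C$, and of their complex derivatives. Put $\mathcal Q=\mathcal S'/\Delta$.

**Lemma 3.** *The space $\mathcal Q$ is an $\mathcal M$-module, compatibly with translations and with multiplication by $x$ and $\tilde x$. Moreover $\mathcal Q=\tilde K\otimes_{\mathbb C[\tilde x^{\pm1}]}\mathcal S'$.*

*Proof.* Let $\mathcal S_R$ be the space of holomorphic functions on $|\operatorname{Re}u|<R$ for which every $\|\cdot\|_{R,N}$ is finite. For $\varphi\in\mathcal S_{R+1}$, the functions
$$\varphi_j(u)=\frac1i\sqrt{j/\pi}\int_{i\mathbb R}e^{j(u-v)^2}\varphi(v)\,dv$$
belong to $\mathcal S$. For $|\operatorname{Re}u|<R$, a shift of contour gives
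$$\varphi_j(u)=\sqrt{j/\pi}\int_{\mathbb R}e^{-js^2}\varphi(u+is)\,ds.$$
By Cauchy's estimate for $\varphi'$, it follows that $\varphi_j\to\varphi$ in $\mathcal S_R$. Every element of $\mathcal S'$ is bounded by one of the norms. Hence $\mathcal S'=\varinjlim_R\mathcal S_R'$.

For a finite effective divisor $\mathfrak d$ in the strip, let $\mathcal S_R(\mathfrak d)$ be the subspace of functions vanishing on $\mathfrak d$. The map
$$\mathcal S'\longrightarrow\varinjlim_{R,\mathfrak d}\mathcal S_R(\mathfrak d)'$$
is onto by the Hahn–Banach theorem, and its kernel is $\Delta$. So the right-hand side is $\mathcal Q$.

Let $m\in\mathcal M$, and let $\mathfrak d_m$ be its polar divisor in $|\operatorname{Re}u|<R+1$. Multiplication by $m$ is continuous from $\mathcal S_{R+1}(\mathfrak d+\mathfrak d_m)$ to $\mathcal S_R(\mathfrak d)$. Transposing gives the action of $\mathcal M$, with the stated compatibilities.

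In particular $\mathcal Q$ is a $\tilde K$-vector space. Since $\Delta$ is a torsion $\mathbb C[\tilde x^{\pm1}]$-module, the last assertion follows. ∎

## 3 Proof of Theorem 1

The matrices $A^{\pm1}$ have finitely many poles in each vertical strip. Choose $c\in\mathbb R$ and $0<\rho<\beta/5$ so that they have none in $|\operatorname{Re}u-c|\le\rho$. Put
$$\Sigma=\{c-\rho<\operatorname{Re}u<c+\beta+\rho\},\qquad \Sigma'=\Sigma\cap(\Sigma-b)=\{|\operatorname{Re}u-c|<\rho\}.$$
A *solution on $\Sigma$* is a holomorphic matrix on $\Sigma$ which satisfies the equation for $u\in\Sigma'$. We first construct solutions at the ends of $\Sigma$, and then glue them.

### 3.1 Case of a matrix with a constant limit

**Proposition 1.** *Let $G\in GL_n(\mathbb C)$. Let $H(u)$ be holomorphic and equal to $G+O(e^{-\delta\operatorname{Im}u})$ at the upper end of $\Sigma-b$, with $\delta>0$. Then the equation*
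$$F(u+b)=H(u)F(u)G^{-1}$$
*has a solution at the upper end of $\Sigma$ which tends to $I$.*

*Proof.* Let $\chi$ be a smooth function of $\operatorname{Re}u$, equal to $0$ to the left and to $1$ to the right of
$$\Sigma_0=\{c+2\rho\le\operatorname{Re}u\le c+\beta-2\rho\}.$$
Put
$$F_0(u)=I+\chi(u)\big(H(u-b)G^{-1}-I\big),\qquad a=F_0^{-1}\bar\partial F_0 .$$
The matrix $a$ is supported in $\Sigma_0$ and is $O(e^{-\delta\operatorname{Im}u})$. Replace it by $0$ for $\operatorname{Im}u\le y_1$, where $y_1$ is large.

Take $k$ and $\delta'$ from Lemma 2 with $L(W)=GWG^{-1}$. For $g$ supported in $\Sigma_0$, put
$$\mathcal Kg(u)=\frac1\pi\iint_{\Sigma_0}k(u-v)g(v)\,d^2v\qquad(u\in\Sigma).$$
Here $|\operatorname{Re}(u-v)|<\beta$, so the only pole met is $v=u$. Hence $\mathcal Kg$ is continuous, $\bar\partial\mathcal Kg=g$ in the sense of distributions, and $\mathcal Kg(u+b)=L\mathcal Kg(u)$ on $\Sigma'$. By Lemma 2, $\mathcal K$ is bounded for the norm $\sup e^{\delta'\operatorname{Im}u}\|g(u)\|$.

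For large $y_1$, the map $g\mapsto-\mathcal K(a(I+g))$ is therefore a contraction. Let $g$ be its fixed point and put $W=I+g$. Then
$$\bar\partial W=-aW,\qquad W(u+b)=GW(u)G^{-1},$$
and $W\to I$ at the upper end. By Weyl's lemma, $F=F_0W$ is holomorphic for $\operatorname{Im}u>y_1$. For $u\in\Sigma'$ we have $F_0(u)=I$ and $F_0(u+b)=H(u)G^{-1}$, which gives the equation. ∎

### 3.2 Gauge transformation

The following slope decomposition is classical. We include a proof because $q$ may be a root of unity.

**Lemma 4.** *There exist $m\ge1$ and $T\in GL_n(\mathbb C((t)))$, where $t=e^{2\pi ibu/m}$, such that*
$$(\sigma T)^{-1}AT=\bigoplus_jt^{\mu_j}A_j(t),\qquad \mu_j\in\mathbb Z,\quad A_j\in GL(\mathbb C[[t]]).$$

*Proof.* It is equivalent to find a basis in which $\Phi$ has a matrix of this form. We enlarge $m$ whenever necessary.

Take $v\neq0$ and a relation $\Phi^dv=\sum_{j<d}a_j\Phi^jv$ with $d$ minimal. Then $a_0\ne0$. We may assume that $\mu=\min_j\operatorname{val}(a_j)/(d-j)$ is an integer. Put $\Phi'=t^{-\mu}\Phi$. On the span of $v,\dots,\Phi'^{d-1}v$, the map $\Phi'$ has a companion matrix $H(t)$ with entries in $\mathbb C[[t]]$, and $H(0)$ is not nilpotent.

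After a constant change of basis, $H(0)=H_1\oplus H_2$, with $H_1$ invertible of positive size and $H_2$ nilpotent. The equation
$$H_{21}+H_{22}\,\sigma Z=Z\,(H_{11}+H_{12}\,\sigma Z)$$
has a solution $Z=\sum_{l\ge1}Z_lt^l$. Indeed, the map $Z_l\mapsto q^{l/m}H_2Z_l-Z_lH_1$ is bijective for each $l$. The graph of $Z$ is a nonzero stable subspace on which $\Phi$ has a matrix in $t^\mu GL(\mathbb C[[t]])$. By induction on the dimension, $\Phi$ has a block triangular matrix whose diagonal blocks $t^{\mu_i}B_i$ are of this kind.

If $\mu_i\ne\mu_j$, the map
$$Z\mapsto t^{\mu_i}B_i\,\sigma Z-t^{\mu_j}ZB_j$$
is bijective on matrices over $\mathbb C((t))$, by a geometric series. We can thus remove all blocks $(i,j)$ with $\mu_i\ne\mu_j$, in order of increasing distance from the diagonal. Finally, group the blocks with equal $\mu_i$ and rescale their bases by powers of $t$. This makes the remaining off-diagonal blocks divisible by $t^{\mu_i}$. ∎

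**Proposition 2.** *At each end of $\Sigma$, the system (1) has an invertible solution $Y_\pm$ which is $O(e^{C|\operatorname{Im}u|})$ together with its inverse.*

*Proof.* The substitution $u\mapsto-u$ reduces us to the upper end. Given $N$, truncate the series of Lemma 4 to obtain a Laurent polynomial matrix $T_N$ and polynomial matrices $A_{j,N}$ with $A_{j,N}(0)=A_j(0)$ and
$$(\sigma T_N)^{-1}AT_N=A^\circ+O(t^N),\qquad A^\circ=\bigoplus_j t^{\mu_j}A_{j,N}(t).$$

Proposition 1, applied to $H=A_{j,N}$ and $G=A_j(0)$, gives a matrix $F_j\to I$. The equation extends $F_j$ to the upper end of $\Sigma-b$, with the same limit. Then
$$Y^\circ=\bigoplus_j e^{\pi i\mu_ju(u-b)/m}\,F_j(u)\,A_j(0)^{u/b}$$
solves $\sigma Y^\circ=A^\circ Y^\circ$.

The Gaussian factors have only exponential growth on vertical strips, since $\operatorname{Im}u^2=2\operatorname{Re}u\operatorname{Im}u$. Hence $(Y^\circ)^{\pm1}=O(e^{C\operatorname{Im}u})$ at the upper end of $\Sigma\cup(\Sigma-b)$, *with an exponent $C$ independent of $N$*.

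The substitution $Y=T_NY^\circ Z$ turns (1) into $\sigma Z=(I+E)Z$, where
$$E=(\sigma Y^\circ)^{-1}\,O(t^N)\,Y^\circ .$$
For large $N$ we have $E=O(e^{-\operatorname{Im}u})$ at the upper end of $\Sigma-b$. Proposition 1 with $G=I$ gives a solution $Z\to I$. Take $Y_+=T_NY^\circ Z$. ∎

### 3.3 End of the proof of Theorem 1

*Part 1.* Glue the trivial bundle on $\Sigma$ by $(u,v)\sim(u+b,A(u)v)$ for $u\in\Sigma'$. This gives a holomorphic vector bundle on $\mathbb C/b\mathbb Z$, which $\tilde x$ identifies with $\mathbb C^*$. Its sections are the solutions on $\Sigma$. The matrices $Y_+$ and $Y_-$ are frames on punctured neighbourhoods of $0$ and $\infty$. They extend it to a bundle $\mathcal E$ on $\mathbb P^1$.

By the Birkhoff–Grothendieck theorem, $\mathcal E$ is a sum of line bundles $\mathcal O(k_j)$. So it has a frame on $\mathbb C^*$ which is meromorphic at $0$ and $\infty$. This frame is an invertible solution $Y$ on $\Sigma$. At the ends it equals $Y_\pm C_\pm(\tilde x)$, where $C_\pm$ are invertible meromorphic germs. Lemma 1(ii), applied to $Y$ and to its inverse transpose, gives $Y\in GL_n(\mathcal M)$. The extension creates poles only in $S+b\mathbb Z$.

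If $Y'$ is any solution with entries in $\mathcal M$, then $Y^{-1}Y'$ is $\sigma$-invariant, so it has entries in $\tilde K$. This proves uniqueness, and also the following fact:

$(*)$ *A square solution with moderate entries and determinant not identically zero is a moderate fundamental matrix.*

Since $\tilde\sigma A=A$, the matrix $\tilde\sigma Y$ is also a moderate fundamental matrix. Hence $\tilde A\in GL_n(\tilde K)$.

*Part 2.* By part 1, the columns of $Y$ form a $\tilde K$-basis of $V^\sharp$. So the natural map
$$\mathcal M\otimes_{\tilde K}V^\sharp\longrightarrow\mathcal M\otimes_KV\tag{3}$$
is an isomorphism. It commutes with both $\sigma$ and $\tilde\sigma$. Taking $\tilde\sigma$-invariants and using $\mathcal M^{\tilde\sigma}=K$ gives a natural isomorphism $(V^\sharp)^\sharp\simeq V$. The same holds with $b$ and $1/b$ exchanged.

By (3), the natural map $V_1^\sharp\otimes V_2^\sharp\to(V_1\otimes V_2)^\sharp$ becomes bijective after tensoring with $\mathcal M$. It is therefore bijective.

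*Part 3.* In a Fuchsian family we can take $Y_+=F\,A_\lambda(0)^{u/b}$ directly from Proposition 1, and similarly for $Y_-$. For $\lambda$ near $\lambda_0$ we keep $c,\rho,\chi,\delta'$ and $y_1$ fixed. We choose $\Lambda$ and $\log A_\lambda(0)$ holomorphic in $\lambda$, which is possible because the inequalities in Lemma 2 are strict. The iterates of the contraction are then holomorphic in $\lambda$ and converge uniformly. So the $\mathcal E_\lambda$ form a holomorphic family of bundles on $\mathbb P^1$.

Choose $N$ such that $\mathcal E_{\lambda_0}(N\infty)$ is generated by its sections and has $H^1=0$. By Grauert's base change theorem, its sections extend holomorphically to nearby $\lambda$. Extend $n$ generically independent sections. They remain generically independent, so they give moderate fundamental matrices by Lemma 1(ii) and $(*)$. The equation extends them meromorphically in $(u,\lambda)$. ∎

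## 4 Proof of Theorem 2

Neither $q$ nor $\tilde q$ is now a root of unity. Theorem 1 computes the solutions after localization in $\tilde x$, and the Fourier transform recovers what this localization loses.

### 4.1 Ranks

Put $e=r+r'$. This function is additive on exact sequences.

**Lemma 5.** *Let $M$ be any $\mathcal D$-module. If $e(M)=0$, then $M=0$. The module $M$ is holonomic if and only if $e(M)<\infty$.*

*Proof.* If $M\ne0$ and $r(M)=0$, then $x$ has an eigenvector $v$. The vectors $\sigma^jv$ are eigenvectors for distinct eigenvalues, so they are independent and $r'(M)>0$. This proves the first assertion.

Consequently, if $e(M)<\infty$, then $M$ has finite length. It contains no copy of $\mathcal D$, because $e(\mathcal D)=\infty$. So it is holonomic. Conversely, for $P\ne0$ the two ranks of $\mathcal D/\mathcal DP$ are the widths of $P$ in $\sigma$ and in $x$, which are finite. Every holonomic module is a quotient of a finite sum of such modules. ∎

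**Lemma 6.** *The operator $\sigma-1$ is surjective on $\mathcal Q$, and its kernel has dimension one over $\tilde K$.*

*Proof.* By Lemma 3, $x-1$ is bijective on $\mathcal Q$. On $\Delta$ it is surjective, with kernel $\bigoplus_{j\in\mathbb Z}\mathbb C\delta_{j/b}$. It is therefore surjective on $\mathcal S'$, with the same kernel. This kernel is free of rank one over $\mathbb C[\tilde\sigma^{\pm1}]$.

By (2), $\sigma-1$ is surjective on $\mathcal S'$, with kernel free of rank one over $\mathbb C[\tilde x^{\pm1}]$. Now tensor with $\tilde K$ and use Lemma 3. ∎

**Proposition 3.** *Let $M$ be holonomic, and put $E^j=\operatorname{Ext}^j_{\mathcal D}(M,\mathcal S')$. Then $E^j=0$ for $j>0$, and the $\tilde{\mathcal D}$-module $E^0$ has the same ranks $r$, $r'$ as $M$.*

*Proof.* The ring $\mathcal D$ is Noetherian, so $M$ has a resolution by free modules of finite rank. The ring $\mathcal R=K[\sigma^{\pm1}]$ is a flat localization of $\mathcal D$ and acts on $\mathcal Q$. By Lemma 3,
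$$\tilde K\otimes E^j=\operatorname{Ext}^j_{\mathcal D}(M,\mathcal Q)=\operatorname{Ext}^j_{\mathcal R}(K\otimes M,\mathcal Q).$$

Let $n=r(M)$. The module $K\otimes M$ has a free resolution $0\to\mathcal R^n\to\mathcal R^n$ given by $\sigma-A$, for some $A\in GL_n(K)$. The groups above are thus the cohomology of
$$\sigma-A:\mathcal Q^n\to\mathcal Q^n.$$
Let $Y$ be a moderate fundamental matrix. By Lemma 3 it acts invertibly and $\tilde K$-linearly on $\mathcal Q^n$, and
$$(\sigma-A)(Yf)=(\sigma Y)(\sigma-1)f.$$
Lemma 6 now gives $r(E^0)=n$, and $r(E^j)=0$ for $j>0$.

The operator $\mathcal F$ identifies the bimodule $\mathcal S'$ with its twist by the automorphisms in (2). These exchange $r$ and $r'$, for both $\mathcal D$ and $\tilde{\mathcal D}$. Applying the preceding result to the twist of $M$, we obtain $r'(E^0)=r'(M)$, and $r'(E^j)=0$ for $j>0$. Lemma 5 for $\tilde{\mathcal D}$ gives $E^j=0$ for $j>0$. ∎

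### 4.2 End of the proof of Theorem 2

For every nonzero left ideal $J$, the module $\mathcal D/J$ is holonomic. Hence $\operatorname{Ext}^1_{\mathcal D}(\mathcal D/J,\mathcal S')=0$, and Baer's criterion gives part 1.

By Proposition 3 and Lemma 5, $\operatorname{Sol}(M)$ is holonomic with the same ranks as $M$. Let $M_0$ be the kernel of the evaluation map. Every element of $\operatorname{Sol}(M)$ vanishes on $M_0$. But $\operatorname{Sol}(M)\to\operatorname{Sol}(M_0)$ is onto by part 1. So $\operatorname{Sol}(M_0)=0$, whence $e(M_0)=0$ and $M_0=0$.

The source and target of the evaluation map have the same finite value of $e$. Its cokernel therefore has $e=0$, and vanishes. Exchanging $b$ and $1/b$ completes part 2.

For part 3, compose solutions with $\mathcal F$ or $\mathcal G$ and use (2). ∎

## 5 Proof of Theorem 3

Write $w=s+ie^{-i\theta}y$ with $s,y$ real. Vertical strips in $u$ are the regions where $s$ is bounded, and $\sigma$ is the shift $w\mapsto w+1$. In this section
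$$\Sigma=\{-\tfrac14<s<\tfrac54\},\qquad \Sigma_0=\{\tfrac14\le s\le\tfrac34\}.$$
Let $\chi(s)$ be smooth, equal to $0$ to the left of $\Sigma_0$ and to $1$ to its right.

### 5.1 A preliminary result

**Lemma 7.** *Let $0<\eta\le\frac\pi4\cos\theta$. Let $A$ and $\Psi$ be holomorphic and invertible on $|s|<2$, with $\Psi(0)=I$ and*
$$\|\Psi(w)\Psi(w')^{-1}\|\le C_0e^{\eta|y-y'|}.$$
*Put $E(w)=A(w)\Psi(w)\Psi(w+1)^{-1}-I$, and suppose that $\|E\|\le\kappa\eta$ on $\Sigma-1$. If $\kappa\le\kappa_0(C_0,\theta)$, then $Y(w+1)=A(w)Y(w)$ has a solution on $\Sigma$ with*
$$Y(0)=I,\qquad \|Y-\Psi\|\le C(C_0,\theta)\,\kappa\,e^{2\eta|y|}.$$
*For fixed $\Psi$ and $\eta$, this solution depends continuously on $E$, taken with the uniform norm.*

*Proof.* The smooth matrix $\Psi_1(w)=(I+\chi E(w-1))\Psi(w)$ satisfies the difference equation for $|s|<\frac14$. It also satisfies $\bar\partial\Psi_1=a\Psi_1$, where $a$ is supported in $\Sigma_0$ and $\|a\|\le C\kappa\eta$. With $k(w)=2\pi i/(e^{2\pi iw}-1)$, consider the equation
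$$Y(w)=\Psi_1(w)-\frac1\pi\iint_{\Sigma_0}\big(k(w-w')-k(-w')\big)\,\Psi_1(w)\Psi_1(w')^{-1}a(w')Y(w')\,d^2w' .$$
For a solution, $\Psi_1^{-1}Y$ is periodic and equals $I$ at $0$, and its $\bar\partial$-derivative is $-\Psi_1^{-1}aY$. So $Y$ is holomorphic and solves the difference equation.

We use the norm $\sup e^{-2\eta|y|}\|Y\|$. Write $k=-2\pi i\,\mathbf 1_{y>0}+k_0$. Then $e^{\pi\cos\theta\,|y|}k_0$ is integrable on $|s|<2$. The two indicator functions restrict the integral to $y'$ between $0$ and $y$. Their contribution is at most $\|Y\|$ times
$$C\kappa\eta\int_0^{|y|}e^{\eta(|y|-y')}e^{2\eta y'}dy'\le C\kappa\,e^{2\eta|y|}.$$
Since $3\eta\le\pi\cos\theta$, the two terms in $k_0$ contribute at most $\|Y\|$ times $C\kappa\eta\,e^{2\eta|y|}$.

The integral operator thus has norm at most $C\kappa$, and it depends continuously on $E$. The Neumann series gives all the assertions. ∎

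### 5.2 Confluence to a differential system

Translate the variable so that $z=z_0+\tau w$. The line $s=0$ is then $\Gamma$. On a fixed strip around $\Gamma$, the matrix $B(e^{2\pi iz})$ is holomorphic and bounded, and so is its derivative.

Take $\Psi(w)=X(z_0+\tau w)$ and $A=I+(q-1)B$. By Gronwall's inequality, the hypothesis on $\Psi$ holds with $\eta=N\varepsilon^2$, where $N$ and $C_0$ do not depend on $\varepsilon$. Both $A$ and $X(z+\tau)X(z)^{-1}$ equal $I+2\pi i\tau B+O(\tau^2)$, uniformly on the strip. Hence $E=O(\varepsilon^4)$, and Lemma 7 applies with $\kappa=O(\varepsilon^2)$.

We obtain a solution $Y_b$ on $\Sigma$, equal to $X+O(\tau)$ for $z$ bounded. It is a moderate fundamental matrix by Lemma 1(ii) and $(*)$.

Let $z$ range over a compact subset of $U$. Write $z=z'+j\tau$, with $z'$ in the strip corresponding to $\Sigma$ and $j=O(1/|\tau|)$. The intermediate points stay in a fixed compact set without poles. So $Y_b(z)Y_b(z')^{-1}$ is a product of $|j|$ factors $I+O(\tau)$, each within $O(\tau^2)$ of the corresponding propagator of the differential system. It follows that $Y_b(z)=X(z)+O(\tau)$.

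Finally $\tilde\sigma$ is the shift $z\mapsto z+1$, so the dual matrix is $Y_b(z+1)^{-1}Y_b(z)$. Its limit $X(z+1)^{-1}X(z)$ is locally constant, because $X(z)$ and $X(z+1)$ solve the same differential system. This proves part 1.

### 5.3 Confluence to a difference system

Now $\xi=h(e^{2\pi i\tau w}-1)/(q-1)$. The inequality $|e^{2\pi i\zeta}-1|\ge c\min(1,\operatorname{dist}(\zeta,\mathbb Z))$ gives
$$|\xi|\ge c'\min\big(\varepsilon^{-2},\operatorname{dist}(w,\tau^{-1}\mathbb Z)\big).\tag{4}$$
The $s$-coordinate of $1/\tau$ is $\varepsilon^{-2}$. Take $\eta=\frac\pi4\cos\theta$ and $\Psi=I$. By (4) there is $s_0$ such that, for small $\varepsilon$, both $A(\xi)$ and its inverse transpose are within $\kappa_0\eta$ of $I$ on the region
$$\operatorname{dist}(s,\varepsilon^{-2}\mathbb Z)\ge s_0-2.\tag{5}$$
We take $s_0$ large enough that the same holds for $A(hw)$ when $|s|\ge s_0-2$.

Lemma 7, applied on the strips $\Sigma\pm s_0$, gives moderate fundamental matrices $Y_b^\pm$. For the limit system it gives solutions $Y^\pm$.

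These solutions are characterized by their growth. Let $Y$ be one of them, and let $Z$ be the solution of the inverse transposed system given by Lemma 7. Then $Z^{\mathsf T}Y$ is periodic, holomorphic and $O(e^{4\eta|y|})$. As $4\eta<2\pi\cos\theta$, it is constant, hence equal to $I$. The same argument shows that any solution which is holomorphic and $O(e^{2\eta|y|})$ on the strip is $Y$ times a constant matrix. In particular the classical right and left solutions, which have polynomial growth there, agree with $Y^\pm$ up to constant right factors.

We have $\xi\to hw$ locally uniformly. Together with (4) and $A(\infty)=I$, this shows that $A(\xi)\to A(hw)$ uniformly on the strips $|s\mp s_0|<2$. By Lemma 7, $Y_b^\pm\to Y^\pm$ locally uniformly on $\Sigma\pm s_0$. The difference equation extends this convergence to the domain stated in the theorem.

It remains to identify the dual matrix. Since $\xi$ has period $1/\tau$, the matrix $Y_b^+(w+1/\tau)$ solves the same system. It is holomorphic and $O(e^{2\eta|y|})$ on $\Sigma+s_0-1/\tau$. This strip and $\Sigma-s_0$ lie in the same component of the region (5), where $A(\xi)^{\pm1}$ are holomorphic and bounded. Finitely many applications of the equation carry the estimate to $\Sigma-s_0$.

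By the characterization above, $\tilde\sigma Y_b^+=Y_b^-C_b^{-1}$ for a constant invertible matrix $C_b$. Hence
$$(\tilde\sigma Y_b^+)^{-1}Y_b^+=C_b\,(Y_b^-)^{-1}Y_b^+ ,$$
which proves part 2. ∎
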